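\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ass}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cg}{\overline G}
\newcommand{\hX}{\widehat X}
\newcommand{\hnu}{\widehat\nu}
\newcommand{\cK}{\mathcal K}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\nrm}[1]{\Vert #1\Vert}

\title[A Berry--Esseen Theorem for Many-Server Queues]{A Berry--Esseen Theorem for Many-Server Queues with General Service Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

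\begin{document}

\begin{abstract}
A queue with $N$ servers, Poisson arrivals of rate $\lambda$ and generally distributed service times is studied in steady state. The distribution function of the centered and scaled number in system is shown to lie within $C/\sqrt\lambda$ of that of the stationary solution to a convolution equation with Gaussian input. The bound is uniform over $N\ge\lambda+\beta_0\sqrt\lambda$, and so covers the Halfin--Whitt regime. Its order is optimal. The assumptions on the service distribution include the lognormal and phase-type families. It follows that the heavy traffic limit gives the probability of delay to within $O(1/\sqrt\lambda)$, the mean queue length to within a bounded number of customers, and the staffing level that meets a delay target to within a bounded number of servers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background, Motivation and Results}

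A service system with offered load $\lambda$ is commonly staffed with $N=\lambda+\beta\sqrt\lambda$ servers. Halfin and Whitt \cite{HW} explained this rule for exponential service times, by showing that the scaled number in system has a nondegenerate limit, both as a process and in steady state. Service times in applications are seldom exponential. In the call center data of \cite{Brown}, for example, they are close to lognormal. For general service times, process limits were obtained by Reed \cite{Reed}, Puhalskii and Reed \cite{PR} and Kaspi and Ramanan \cite{KR13}. Convergence of the stationary distributions was proved by Aghajani and Ramanan \cite{AR}.

These theorems are meant to justify replacing a system of a given finite size by its limit, but they do not say how large the resulting error is. They determine the mean queue length, or the number of servers needed to meet a delay target, only up to $o(\sqrt\lambda)$. For exponential service times, explicit formulas show that both errors are in fact bounded \cite{JLZ11,BDF}. The objective of this paper is to prove the same for general service times.

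Let the service distribution $G$ have mean one. Let $Z$ be the centered stationary Gaussian process with covariance $\int_{|t|}^\infty(1-G(u))\,du$, and let $X_\beta$ be the stationary solution to
\begin{equation}\label{eq-limit}
X_\beta(t)=Z(t)+\int_0^\infty\big(X_\beta(t-u)-\beta\big)^+\,G(du),\qquad t\in\R .
\end{equation}
Let $X$ be the stationary number of customers in the M/GI/$N$ queue, and set $\beta=(N-\lambda)/\sqrt\lambda$. Our main result (Theorem \ref{th-BE}) is that, for every $m$ and $\beta_0>0$,
\begin{equation}\label{eq-intro}
\left|\P\Big(\frac{X-\lambda}{\sqrt\lambda}\le k\Big)-\P\big(X_\beta(0)\le k\big)\right|\le\frac{C}{(1+|k|)^m\sqrt\lambda},\qquad k\in\R,
\end{equation}
whenever $\lambda\ge1$ and $\beta\ge\beta_0$. The constant depends only on $G$, $m$ and $\beta_0$, and the order $1/\sqrt\lambda$ cannot be improved. We assume that $G$ has all moments and a bounded, Lipschitz hazard rate. For the moments of the queue length and the waiting time, a bounded and rapidly decaying density is enough (Theorem \ref{th-general} and Corollary \ref{cor-mom}). Corollary \ref{cor-staff} shows that square root staffing is accurate to within a bounded number of servers.

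A pathwise comparison with the limit is not expected to give \eqref{eq-intro}. Waiting shifts the service noise by a time of order $\lambda^{-1/2}$, and this moves a Brownian path by an amount of order $\lambda^{-1/4}$. We therefore compare expectations, using three observations.

First, the $N$-server system satisfies \eqref{eq-limit} exactly, with $Z$ replaced by a compensated sum over customers. The waiting time of a customer is determined when the customer arrives, so this sum is a martingale in the arrival time. We replace its increments by Gaussian ones, one instant at a time. Waiting then enters only through a covariance kernel, and this kernel is Lipschitz in the time shift.

Second, the solution map of \eqref{eq-limit} is monotone and convex, although it is neither smooth nor a contraction. Convexity shows that the influence of the distant past decays rapidly. Monotonicity permits a Gaussian integration by parts, which bounds the third derivative of the map by occupation densities at the threshold $\beta$.

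Third, a level crossing identity expresses the distribution function of $X$ as the covariance of the departure rate with a \emph{Lipschitz} function of $X$. This allows us to pass to indicator functions with no loss in the rate.

\subsection{Relation to Prior Work}

Steady-state limits in the Halfin--Whitt regime were found for deterministic service times in \cite{JMM} and for lattice distributions with finite support in \cite{GM}. Tightness for general service times was proved in \cite{GG} and extended to heavy tails in \cite{GL}. Li and Goldberg \cite{LG} obtained moment bounds that are uniform in $N$, which we use. The convergence theorem of \cite{AR} allows renewal arrivals. It assumes a bounded hazard rate with a bounded derivative, a moment of order $3+\epsilon$ and further smoothness of the density. Its proof rests on tightness and uniqueness of an invariant law, and gives no rate.

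Rates are known for models with a finite-dimensional description. Janssen, van Leeuwaarden and Zwart derived expansions for deterministic \cite{JLZ08} and exponential \cite{JLZ11} service times, the latter refining the staffing theory of \cite{BMR}. Gurvich \cite{Gur} treated Markov chain models whose diffusion approximations are uniformly exponentially ergodic. Braverman, Dai and Feng \cite{BDF} proved Wasserstein and Kolmogorov bounds for the Erlang-A and Erlang-C models. The closest earlier result is that of Braverman and Dai \cite{BD}, who obtained the order $1/\sqrt\lambda$ for Wasserstein and polynomial test functions in the M/Ph/$N$+M queue. Their constant depends on the phase-type distribution and on the abandonment rate, which must be positive. To our knowledge, no rate was known when the limit is truly infinite-dimensional, as it is for lognormal service times.

Several ingredients are borrowed. Equation \eqref{eq-limit} is the convolution equation of Reed \cite{Reed}, posed on the whole line. The formula for functionals of the age measure in Proposition \ref{prop-rep} is a version of the representation of Kaspi and Ramanan \cite{KR13}. Lemma \ref{lem-cross} is the stationary, prelimit counterpart of their description of the number in system as an It\^o process with constant diffusion coefficient. The interpolation is Lindeberg's method for martingales (see \cite{Bol}), and is related to the generator comparisons in \cite{Gur,BD}. We also use Kac's formula for moments of occupation times, and a monotonicity argument for anticoncentration in the spirit of Erd\H os \cite{Erd}.

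\subsection{Outline of the Paper}

Section \ref{sec-model} describes the model, and Section \ref{sec-main} states the results. Section \ref{sec-rep} contains the representation of the $N$-server system. Section \ref{sec-cont} studies the solution map of \eqref{eq-limit}. Section \ref{sec-conv} carries out the interpolation and is the core of the paper. The main results are deduced in Section \ref{sec-proofs}.

\subsection{Notation and Terminology}

We write $\cg=1-G$ and $\br t=1+|t|$. Functions defined on $[0,\infty)$, including $\cg$, are extended by zero to $(-\infty,0)$. Convolution on $\R$ is denoted by $*$, and $\nrm\cdot_p$ is the norm of $L^p(\P)$. All processes are taken to be jointly measurable.

The relation $A\lesssim B$ means $A\le CB$, where $C$ may depend on $G$, on $\beta_0$, on the function $f$ fixed below and on exponents such as $m,p,q$. The constant never depends on $N$, $\lambda$, $k$ or on time parameters. We often use that, for $q\ge2$,
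\[
\br{t-u}^{-q}\br{u-s}^{-q}\le\br{t-s}^{-q},\qquad\int_\R\br{t-u}^{-q}\br{u-s}^{-q}\,du\lesssim\br{t-s}^{-q}.
\]
Finally, $T_0=0,T_1,T_2,\dots$ is a random walk with step distribution $G$, independent of everything else. Its renewal function $U(t)=\sum_{n\ge0}\P(T_n\le t)$ satisfies $U(t)\lesssim\br t$.

\section{Description of the Model}\label{sec-model}

\subsection{The $N$-server model}

Customers are the points $(a_j,v_j)$ of a Poisson random measure $\mathcal P$ on $\R\times(0,\infty)$ with intensity $\lambda\,ds\,G(dv)$. Here $a_j$ is the arrival time and $v_j$ the service time. There are $N>\lambda$ identical servers, which take customers in order of arrival and do not idle while a customer waits. The distribution $G$ has mean one and a density $g$.

We work with the stationary version of the system, that is, the monotone limit of systems started empty in the remote past \cite[Chapter XII]{Asm}. Let $W(s)$ be the time that a customer arriving at $s$ would wait. It is determined by the points with $a_j<s$ and is predictable for the filtration of $\mathcal P$. Customer $j$ enters service at time $\tau_j=a_j+W(a_j)$.

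\subsection{State Descriptor}

Let $X(t)$ be the number in system and $Q(t)=(X(t)-N)^+$ the number waiting. As in \cite{KR11,KR13}, let $\nu_t$ be the measure of ages of customers in service:
\[
\nu_t(f)=\sum_jf(t-\tau_j)\,\ind_{[0,v_j)}(t-\tau_j).
\]
Set
\[
\ve=\lambda^{-1/2},\quad\beta=\ve(N-\lambda),\quad\hX(t)=\ve\big(X(t)-\lambda\big),\quad\hnu_t(f)=\ve\Big(\nu_t(f)-\lambda\int_0^\infty f\cg\,du\Big).
\]
The time argument is omitted when it is zero. We use the following known facts.
\begin{enumerate}
\item[(F1)] Inserting a customer, or removing a server, does not decrease the waiting time of any other customer. This is monotonicity of the Kiefer--Wolfowitz recursion \cite[Chapter XII]{Asm}.
\item[(F2)] $W$ has the stationary waiting time distribution, and $\P(W>0)=\P(X\ge N)$. By the distributional form of Little's law \cite{HN}, $\lambda^j\E W^j=\E[Q(Q-1)\cdots(Q-j+1)]$ for $j\in\N$.
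\item[(F3)] If $G$ has all moments, then for every $r\ge5/2$ there is $C_r<\infty$, depending only on $r$ and $G$, such that $\P((1-\lambda/N)Q\ge u)\le C_ru^{-r/2}$ for all $u>0$ and $\lambda<N$. This is the Poisson case of \cite[Theorem 2]{LG}.
\item[(F4)] If the hazard rate $h=g/\cg$ is bounded, then the departure process has stochastic intensity $\nu_t(h)$ with respect to the history of arrivals, service entries and departures. Almost surely, no two arrivals or departures coincide. See \cite[Section 5]{KR11} and \cite[Section 4]{KR13}.
\end{enumerate}

\section{Main Results}\label{sec-main}

\subsection{Basic Assumptions}

The following two assumptions are in force throughout.

\begin{ass}\label{as-g}
For every $q<\infty$, $\sup_{u\ge0}\br u^qg(u)<\infty$.
\end{ass}

\begin{ass}\label{as-load}
We have $\lambda\ge1$ and $\beta\ge\beta_0$, where $\beta_0>0$ is fixed.
\end{ass}

For the results on distribution functions we strengthen the first of them.

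\medskip\noindent
{\bf Assumption \ref{as-g}$'$.} {\em Assumption \ref{as-g} holds, and $h$ is bounded and Lipschitz continuous on $[0,\infty)$.}
\medskip

When $h$ is bounded, Assumption \ref{as-g} just says that $G$ has all moments. Assumption \ref{as-g}$'$ holds for lognormal and phase-type distributions, and for gamma distributions with shape at least two. Assumption \ref{as-g} also admits uniform distributions, and Weibull and gamma distributions with shape at least one.

\subsection{The Limit Equation}

Fix a bounded Lipschitz function $f$ on $[0,\infty)$. Set $\gamma=f\cg$, and let $\gamma'$ be its derivative on $(0,\infty)$. By Assumption \ref{as-g}, $\cg(u)+|\gamma(u)|+|\gamma'(u)|\lesssim\br u^{-q}$ for every $q$.

For $b>0$, let $\mathcal C_b$ be the class of convex, nondecreasing, $1$-Lipschitz functions $\varphi$ on $\R$ with $0\le\varphi(x)\le(x-b)^+$. The basic example is $\varphi_\beta(x)=(x-\beta)^+$.

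\begin{defn}\label{def-map}
Let $\varphi\in\mathcal C_b$ and let $y=(z,r)$ be an $\R^2$-valued process on $\R$. A \emph{solution} for $(y,\varphi)$ is a pair of processes $(x,\varrho)$ such that $\sup_t\nrm{x(t)}_p<\infty$ for all $p$ and, at every time almost surely,
\begin{equation}\label{eq-map}
x=z+g*\varphi(x),\qquad\varrho=r-\gamma(0)\varphi(x)-\gamma'*\varphi(x).
\end{equation}
When the solution exists and is unique up to modification, it is denoted by $\Lambda_\varphi(y)$.
\end{defn}

Let $\mathcal B$ be a Gaussian white noise on $\R\times(0,\infty)$ with intensity $ds\,G(dv)$, independent of $\mathcal P$. Define the stationary Gaussian process
\begin{equation}\label{eq-gauss}
y^\infty(t)=\iint\big(1,f(t-s)\big)\,\ind_{[0,v)}(t-s)\,\mathcal B(ds,dv).
\end{equation}
Its first component is the process $Z$ in \eqref{eq-limit}.

\begin{prop}\label{prop-exist}
For every $\beta>0$, the solution $(X_\beta,\nu_\beta(f))=\Lambda_{\varphi_\beta}(y^\infty)$ exists, is unique and is stationary. The random variable $X_\beta=X_\beta(0)$ has a density, which is bounded by a constant depending only on $G$.
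\end{prop}

For exponential service times, $X_\beta-\beta$ is the stationary diffusion of Halfin and Whitt.

\subsection{Statements of Main Results}

\begin{theorem}\label{th-BE}
Suppose Assumption \ref{as-g}$'$ holds. For every $m\in\N$ there is $C=C(G,\beta_0,m)<\infty$ such that
\[
\big|\P(\hX\le k)-\P(X_\beta\le k)\big|\le\frac{C}{\br k^m\sqrt\lambda},\qquad k\in\R.
\]
Moreover, the supremum over $k$ of the left-hand side is at least $c_0/\sqrt\lambda$, where $c_0=c_0(G,\beta_0)>0$.
\end{theorem}

Integration in $k$ gives the order $1/\sqrt\lambda$ in the Wasserstein distance as well. Theorem \ref{th-BE} is deduced from the following estimate, which involves the age measure and needs less regularity.

\begin{theorem}\label{th-general}
Let $f$ be bounded and Lipschitz, $c\in\{0,1\}$ and $m\in\N$. Let $F_k(x)=(x-k)^+$ with $k\ge-1$, or $F_k(x)=(k-x)^+$ with $k\le1$. Then
\[
\Big|\E\big[(c+\hnu(f))F_k(\hX)\big]-\E\big[(c+\nu_\beta(f))F_k(X_\beta)\big]\Big|\le\frac{C}{\br k^m\sqrt\lambda},
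\]
where $C$ depends only on $G$, $\beta_0$, $f$ and $m$.
\end{theorem}

\subsection{Corollaries of the Main Results}

\begin{cor}\label{cor-mom}
For every $j\in\N$, both $\E(Q/\sqrt\lambda)^j$ and $\E(\sqrt\lambda\,W)^j$ are within $C(G,\beta_0,j)/\sqrt\lambda$ of $\E[((X_\beta-\beta)^+)^j]$. In particular,
\[
\big|\E Q-\sqrt\lambda\,\E(X_\beta-\beta)^+\big|\le C(G,\beta_0).
\]
\end{cor}

\begin{cor}\label{cor-staff}
Suppose Assumption \ref{as-g}$'$ holds, and set $\alpha(\beta)=\P(X_\beta>\beta)$.
\begin{enumerate}
\item[(a)] $|\P(W>0)-\alpha(\beta)|\le C(G,\beta_0)/\sqrt\lambda$.
\item[(b)] The function $\alpha$ is a decreasing homeomorphism of $(0,\infty)$ onto $(0,1)$. For $\alpha_*\in(0,1)$, the least $N>\lambda$ for which $\P(W>0)\le\alpha_*$ equals
\[
\lambda+\alpha^{-1}(\alpha_*)\sqrt\lambda+O(1)\qquad\text{as }\lambda\to\infty.
\]
\end{enumerate}
\end{cor}

\begin{remark}
{\em The results are confined to Poisson arrivals and to service distributions with a bounded density and all moments. The constants are not computed, and we make no claim about their behavior as $\beta_0\downarrow0$.}
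\end{remark}

\section{Representation of the System Dynamics}\label{sec-rep}

\subsection{Preliminary Estimates}

\begin{lemma}\label{lem-prelim}
For every $p$, $\nrm{\ve Q}_p\lesssim1$ and $\nrm W_p\lesssim\ve$. Also, $\P(X=j)\le\ve$ for every integer $j$.
\end{lemma}

\begin{proof}
Since $\ve/(1-\lambda/N)=1/\beta+\ve\lesssim1$, the first bound follows from (F3). For integer $p$, (F2) then gives $\nrm W_p\le\nrm Q_p/\lambda\lesssim\ve$.

The set $\{(s,v):s\le0<s+v\}$ has intensity $\lambda$. The points of $\mathcal P$ in it can be realized as the first $\Pi$ terms of an i.i.d.\ sequence, where $\Pi$ is an independent Poisson variable with mean $\lambda$. Condition on this sequence and on the points outside the set. Each customer in the set is present at time zero, and by (F1) its insertion makes no other customer leave earlier. Thus $X$ is a strictly increasing function of $\Pi$, and $\P(X=j)\le\max_n\P(\Pi=n)\le\ve$.
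\end{proof}

\subsection{A Useful Representation}

Let $m_v=\ind_{[0,v)}-\cg$, so that $\int m_v\,G(dv)=0$. A customer who arrives at time $s$, waits for time $w$ and has service time $v$ is assigned the $\R^2$-valued function
\[
\xi_{s,w,v}(t)=\big(\cg(t-s),\gamma(t-s)\big)+\big(1,f(t-s-w)\big)\,m_v(t-s-w).
\]
It vanishes for $t<s$, and $\xi_{s,0,v}(t)$ is the integrand in \eqref{eq-gauss}. For every $q$,
\begin{equation}\label{eq-xibound}
|\xi_{s,w,v}(t)|\lesssim\br w^q\br v^q\br{t-s}^{-q}.
\end{equation}
For an interval $I\subseteq\R$, define
\begin{align*}
y^N_I(t)&=\ve\iint_{s\in I}\xi_{s,W(s),v}(t)\,\big(\mathcal P(ds,dv)-\lambda\,ds\,G(dv)\big),\\
y^\infty_I(t)&=\iint_{s\in I}\xi_{s,0,v}(t)\,\mathcal B(ds,dv),
\end{align*}
and write $y^N=y^N_\R$.

\begin{defn}
A process $z$ is \emph{admissible} if for every $p$ there is $C_p<\infty$ such that, for all $n$ and $t_1,\dots,t_n\in\R$,
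\[
\Big\Vert\sum_iz(t_i)\Big\Vert_p^2\le C_p\sum_{i,j}\br{t_i-t_j}^{-2}.
\]
An $\R^2$-valued process is admissible if both of its components are.
\end{defn}

Sums of admissible processes are admissible, and so is the product of an admissible process with the indicator of an interval. Whenever we call a process admissible, the constants $C_p$ will be $\lesssim1$.

\begin{lemma}\label{lem-noise}
The processes $y^N_I$ and $y^\infty_I$ are admissible, and
\begin{equation}\label{eq-L2}
\nrm{y^N_I(t)}_2^2+\nrm{y^\infty_I(t)}_2^2\lesssim\int_{I\cap(-\infty,t]}\br{t-s}^{-4}\,ds.
\end{equation}
Any process with $\nrm{z(t)}_p\lesssim\br{t-s}^{-2}$ for some $s$ and all $t,p$ is also admissible.
\end{lemma}

\begin{proof}
Let $b(s)=\sum_i\br{t_i-s}^{-2}$. This function changes by at most a bounded factor over a unit interval, so
\[
\sup_sb(s)^2\lesssim\int b^2\,ds\lesssim\sum_{i,j}\br{t_i-t_j}^{-2}.
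\]
The last assertion follows from Minkowski's inequality.

The function $\psi(s,v)=\sum_i\xi_{s,W(s),v}(t_i)$ is predictable, and $|\psi|\lesssim\br{W(s)}^2\br v^2b(s)$. For $p\ge2$, Kunita's inequality \cite[Theorem 4.4.23]{App} bounds $\E|\sum_iy^N_I(t_i)|^p$ by a constant times
\[
\E\Big(\iint|\psi|^2\,ds\,G(dv)\Big)^{p/2}+\ve^{p-2}\,\E\iint|\psi|^p\,ds\,G(dv).
\]
By Minkowski's inequality and Lemma \ref{lem-prelim}, both terms are $\lesssim(\int b^2)^{p/2}$. The Gaussian case is a variance computation. The bound \eqref{eq-L2} follows from the It\^o isometry and \eqref{eq-xibound}.
\end{proof}

\begin{prop}\label{prop-rep}
The pair $(\hX,\hnu(f))$ is a solution for $(y^N,\varphi_\beta)$.
\end{prop}

\begin{proof}
For $a\le\tau$,
\[
\gamma(t-a)-\gamma(t-\tau)=\gamma(0)\ind_{[a,\tau)}(t)+(\gamma'*\ind_{[a,\tau)})(t).
\]
Also $f\ind_{[0,v)}=\gamma+fm_v$ and $Q=\sum_j\ind_{[a_j,\tau_j)}$. Summing over customers gives
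\[
\nu_t(f)=\sum_j\big[\gamma(t-a_j)+(fm_{v_j})(t-\tau_j)\big]-\gamma(0)Q(t)-(\gamma'*Q)(t).
\]
The sum converges absolutely by \eqref{eq-xibound}, and its compensator is $\lambda\int\gamma$. Since $\ve Q=\varphi_\beta(\hX)$, this is the second equation in \eqref{eq-map}. For the first, take $f=1$, so that $\gamma(0)=1$ and $\gamma'=-g$, and use $X=Q+\nu(1)$. The moment condition on $\hX$ follows from this equation and Lemmas \ref{lem-prelim} and \ref{lem-noise}.
\end{proof}

\subsection{A Level Crossing Identity}

\begin{lemma}\label{lem-cross}
Suppose Assumption \ref{as-g}$'$ holds. For every $k$ in the lattice $\ve(\Z-\lambda)$,
\[
\P(\hX\ge k)=\E\big[\hnu(h)(\hX-k)^+\big],\qquad\P(\hX<k)=-\E\big[\hnu(h)(k-\hX)^+\big].
\]
\end{lemma}

\begin{proof}
Let $p_j=\P(X=j)$ and $D=\nu(h)-\lambda$. Since $\int h\cg=1$, we have $\hnu(h)=\ve D$. In steady state, jumps from $j$ to $j+1$ and from $j+1$ to $j$ occur at the same rate. By (F4), this says that
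\[
\lambda(p_j-p_{j+1})=\E[D;X=j+1],\qquad j\in\Z.
\]
Summation gives $\lambda p_j=\E[D;X>j]=-\E[D;X\le j]$. Now sum the first expression over $j\ge i$ and the second over $j<i$, where $k=\ve(i-\lambda)$.
\end{proof}

\section{Continuity Properties}\label{sec-cont}

This section concerns the first equation in \eqref{eq-map}, which determines the second.

\subsection{Existence}

\begin{lemma}\label{lem-exist}
Let $z$ be admissible and $\varphi\in\mathcal C_b$ with $b\ge\beta_0/2$. The iterates $x_0=z$, $x_{n+1}=z+g*\varphi(x_n)$ increase to a solution $x$ with $\sup_t\nrm{x(t)}_p\lesssim1$ for all $p$.
\end{lemma}

\begin{proof}
Let $B_n(t)=\sum_{i<n}z(t-T_i)$, and let $M(t)$ be the expectation of $\sup_{n\ge0}(B_n(t)-bn)$ over the walk alone. Conditioning on the first step gives $M\ge(z-b+g*M)^+$. By induction, $\varphi(x_n)\le M$, and hence $z\le x_n\le z+g*M$. It therefore suffices to show that $\nrm{M(t)}_p\lesssim1$.

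Since $\P(T_j<j/2)$ decays exponentially, $\nrm{\br{T_j}^{-2}}_p\lesssim\br j^{-2}$. Admissibility, applied conditionally on the walk, gives
\[
\nrm{B_n(t)}_{2p}^2\lesssim\Big\Vert\sum_{i,j<n}\br{T_i-T_j}^{-2}\Big\Vert_p\lesssim n
\]
for every $p\ge1$. As $(B_n-bn)^+\le|B_n|^5/(bn)^4$, we obtain $\nrm{M(t)}_p\lesssim\sum_{n\ge1}n^{5/2-4}<\infty$.
\end{proof}

The construction is causal: $x(t)$ depends only on the restriction of $z$ to $(-\infty,t]$. If $z$ is changed only on $[s,0]$, then $x$ is unchanged before time $s$. On $[s,0]$ it is the unique solution to a Volterra equation with a bounded kernel and a Lipschitz nonlinearity.

\subsection{Decay of the Linearized Equation}

Given a solution $x$, let $\pi(u)=\varphi'(x(u))\in[0,1]$, where $\varphi'$ is the left derivative. Define
\[
P\psi=g*(\pi\psi),\qquad\Gamma(t,u)=\sum_{n\ge0}\big(P^ng(\cdot-u)\big)(t),\qquad(\Gamma\psi)(t)=\int\Gamma(t,u)\psi(u)\,du.
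\]
For integrable $\psi$ supported in $[s,0]$, the equation $d=\psi+Pd$ on $[s,0]$ has the solution $d=\psi+\Gamma(\pi\psi)$. Since $\pi\le1$,
\begin{equation}\label{eq-crude}
1+\int_s^t\Gamma(t,u)\,du\le U(t-s).
\end{equation}
A much better bound holds with a random constant.

\begin{lemma}\label{lem-green}
Let $z$ be admissible, let $\varphi\in\mathcal C_b$ with $b\ge\beta_0$, and let $x$ be a solution. For every $q$ and $s\le0$ there is a random variable $\Xi\ge1$ such that $\nrm\Xi_p\lesssim\br s$ for all $p$, and
\[
\Gamma(t,u)\le\Xi\,\br{t-u}^{-q},\qquad s\le u\le t\le0.
\]
Here the constants may also depend on the moment bounds for $x$.
\end{lemma}

\begin{proof}
We compare $x$ with a system whose threshold is lower by $\delta=\beta_0/2$. Let $\bar\varphi=\varphi(\cdot+\delta)\in\mathcal C_{b-\delta}$ and
\[
\bar z=\big(z+g*(\varphi(x)\ind_{(-\infty,s)})\big)\ind_{[s,0]}.
\]
The convolution term has $L^p$ norm $\lesssim\cg(t-s)$, so $\bar z$ is admissible by Lemma \ref{lem-noise}. Let $\bar x$ be the solution given by Lemma \ref{lem-exist} for $(\bar z,\bar\varphi)$. It vanishes before time $s$.

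Write $P_s\psi=P(\psi\ind_{[s,0]})$. On $[s,0]$, the function $d=\bar x-x+\delta$ is bounded, and convexity gives
\[
d=\delta+g*\big((\varphi(x+d)-\varphi(x))\ind_{[s,0]}\big)\ge\delta+P_sd.
\]
Iterating this inequality, and using $d\le\delta+g*\bar\varphi(\bar x)$, we find that on $[s,0]$
\[
\sum_{n\ge0}P_s^n1\le D:=1+\delta^{-1}\sup_{[s,0]}\,g*\bar\varphi(\bar x).
\]
By Jensen's inequality, $D^p\lesssim1+\int_s^0\bar\varphi(\bar x(u))^p\,du$. Hence $\E D^p\lesssim\br s$ for every $p$.

Now fix the path $x$ and $t\in[s,0]$, and run the walk $t-T_n$. After each step, at position $u$, let it survive with probability $\pi(u)\ind_{[s,0]}(u)$. If $J$ is the number of steps survived, then $\P(J\ge n)=P_s^n1(t)$. From every starting point, the probability of surviving $n_0=\lceil2D\rceil$ steps is therefore at most $1/2$. By the Markov property, $\P(J\ge n)\le2^{-\lfloor n/n_0\rfloor}$. For $u\ge s$, with expectations over the walk only,
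\begin{align*}
\Gamma(t,u)&=\sum_n\E[g(t-T_n-u);J\ge n]\\
&\lesssim\br{t-u}^{-q}\sum_n\big\Vert\br{T_n}^q\big\Vert_2\,\P(J\ge n)^{1/2}\lesssim\br{t-u}^{-q}D^{q+1}.
\end{align*}
Take $\Xi$ to be a constant multiple of $D^{q+1}$.
\end{proof}

\subsection{Continuity of the Solution Map}

\begin{lemma}\label{lem-stab}
For $i=1,2$, let $z_i$ be admissible, let $\varphi_i\in\mathcal C_{\beta_0}$, and let $x_i$ be a corresponding solution. Set $\delta=\sup|\varphi_1-\varphi_2|$. Then for all $t$ and $p\ge1$,
\[
\nrm{x_1(t)-x_2(t)}_p\lesssim\delta+\nrm{z_1(t)-z_2(t)}_p+\int_{-\infty}^t\br{t-u}^{-2}\nrm{z_1(u)-z_2(u)}_{2p}\,du.
\]
In particular, solutions are unique.
\end{lemma}

\begin{proof}
By a time shift, assume $t=0$. Let $\pi$, $P_s$ and $\Gamma$ be associated with $x_1$, and let $d=x_1-x_2$. By convexity, $\varphi_1(x_1)-\varphi_2(x_2)\le\pi d+\delta$. Thus on $[s,0]$ we have $d\le\psi+P_sd$, where
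\[
\psi=|z_1-z_2|+\delta+\psi_s,\qquad\psi_s=g*\big(|\varphi_1(x_1)-\varphi_2(x_2)|\ind_{(-\infty,s)}\big).
\]
It follows that $d(0)\le\psi(0)+\int_s^0\Gamma(0,u)\psi(u)\,du$. Lemma \ref{lem-green}, with $q=3$ and $s=u$, gives $\nrm{\Gamma(0,u)}_{2p}\lesssim\br u^{-2}$. Since $\nrm{\psi_s(u)}_{2p}\lesssim\br{u-s}^{-2}$, the contribution of $\psi_s$ vanishes as $s\to-\infty$. This bounds $\nrm{d(0)^+}_p$, and exchanging the indices bounds the negative part.

So far the constant depends on the moments of the $x_i$, which is enough for uniqueness. By uniqueness, each $x_i$ is the solution of Lemma \ref{lem-exist}, whose moments are $\lesssim1$.
\end{proof}

Thus $\Lambda_\varphi(y)$ is defined for every admissible $y$ and $\varphi\in\mathcal C_{\beta_0}$, and both of its components have moments $\lesssim1$, uniformly in time.

\subsection{Dependence on a Gaussian Coordinate}\label{subs-coord}

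For $a<t$, let $E=\{(u,v):a<u\le t<u+v\}$, and set
\[
\sigma_{a,t}^2=\int_0^{t-a}\cg(u)\,du,\qquad\zeta_{a,t}=\mathcal B(E)/\sigma_{a,t}.
\]
Then $\zeta=\zeta_{a,t}$ is standard normal. The variance $\sigma^2=\sigma^2_{a,t}$ is at most one and is comparable to $(t-a)\wedge1$.

Let $y$ be the sum of $y^\infty_{(a,\infty)}$ and a process independent of the restriction of $\mathcal B$ to times after $a$. Orthogonal projection gives
\begin{equation}\label{eq-coord}
y=y^\circ+\sigma\zeta\,\omega,\qquad\omega=\sigma^{-2}\iint_E\xi_{u,0,v}\,du\,G(dv),
\end{equation}
where $y^\circ$ is independent of $\zeta$. The function $\omega=(\omega_1,\omega_2)$ is deterministic and vanishes up to time $a$. It satisfies $0\le\omega_1\le1$, $\omega_1(t)=1$ and $|\omega_2|\le\sup|f|$.

Fix $y^\circ$ and regard $(x,\varrho)=\Lambda_\varphi(y)$ as a function of $\zeta$. The path up to time $a$ does not depend on $\zeta$. Since $\varphi$ is nondecreasing and $1$-Lipschitz, comparison for the Volterra equation shows that
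\begin{equation}\label{eq-slope}
\text{the difference quotients of }\zeta\mapsto x(t)\text{ lie in }[\sigma,\ \sigma U(t-a)].
\end{equation}
Similarly, $\zeta\mapsto\varrho(t)$ is Lipschitz with constant $\lesssim\br{t-a}$.

\section{Convergence Results}\label{sec-conv}

Throughout this section, $f$, $c$, $m$ and $F_k$ are as in Theorem \ref{th-general}.

\subsection{The Interpolation}

Fix a smooth probability density $\vartheta$ supported in $[0,1]$, and let $\chi_0(x)=\int(x-\ve u)^+\vartheta(u)\,du$. Set $\chi(x)=\chi_0(x-\beta)$. Set $F(x)=\chi_0(x-k)$ or $F(x)=\chi_0(k-x)$, according to the form of $F_k$. Then $\chi\in\mathcal C_\beta$, and
\[
|\chi-\varphi_\beta|\le\ve,\qquad|F-F_k|\le\ve,\qquad|\chi'''|+|F'''|\lesssim\ve^{-2}.
\]
Both $\chi''$ and $F''$ are probability densities, each supported in an interval of length $\ve$. Moreover,
\begin{equation}\label{eq-supp}
|F(x)|\le\br x,\qquad|F'|\le1,\qquad\br k\le2\br x\ \text{ on the supports of $F$ and $F_k$}.
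\end{equation}
For admissible $y$, with $(x,\varrho)=\Lambda_\chi(y)$, define
\[
\Phi(y)=\int_{-1}^0(c+\varrho(t))\,F(x(t))\,dt.
\]
The aim of the section is the following estimate.

\begin{prop}\label{prop-key}
$|\E\Phi(y^N)-\E\Phi(y^\infty)|\lesssim\ve\br k^{-m}$.
\end{prop}

We interpolate through the admissible processes
\[
y^s=y^N_{(-\infty,s]}+y^\infty_{(s,\infty)},\qquad s\le0.
\]
Note that $y^s=y^N$ up to time $s$, so that $\Phi(y^0)=\Phi(y^N)$. Let $V$ have law $G$ and be independent of $\mathcal P$ and $\mathcal B$. For a given $s$, put
\[
\xi=\xi_{s,W(s),V},\qquad\xi^\circ=\xi_{s,0,V}.
\]

\begin{lemma}\label{lem-interp}
The function $s\mapsto\E\Phi(y^s)$ is continuously differentiable, with derivative
\begin{equation}\label{eq-interp}
\begin{split}
&\frac12\,\E\big[D^2\Phi(y^s)(\xi,\xi)-D^2\Phi(y^s)(\xi^\circ,\xi^\circ)\big]\\
&\qquad+\frac\ve2\int_0^1(1-\theta)^2\,\E\big[D^3\Phi(y^s+\theta\ve\xi)(\xi,\xi,\xi)\big]\,d\theta.
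\end{split}
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\ve$ is fixed. Let $s_0\le-1$, and for $a,b\in[s_0,0]$ let $y^{a,b}=y^N_{(-\infty,a]}+y^\infty_{(b,\infty)}$. These processes all agree before time $s_0$. Given that common past, $\Phi$ is a function of the restriction of $y$ to $[s_0,0]$, through a Volterra equation with a bounded kernel. The derivatives of $\chi$ and $F$ of every positive order are bounded. Hence $\Phi$ is three times continuously differentiable on $L^8([s_0,0];\R^2)$. Its derivatives are bounded by a polynomial in the norm of $y$, whose coefficients depend on the past and have all moments.

The path $a\mapsto y^{a,b}$ in $L^8$ consists of finitely many jumps and an absolutely continuous part. The chain rule and the compensation formula for $\mathcal P$ give
\[
\partial_a\E\Phi(y^{a,b})=\lambda\,\E\big[\Phi(y^{a,b}+\ve\xi)-\Phi(y^{a,b})-\ve D\Phi(y^{a,b})\xi\big],\qquad\xi=\xi_{a,W(a),V}.
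\]
The increment $y^{a,b}-y^{a,b+\Delta}$ is a centered Gaussian element of $L^8$, independent of $\mathcal P$ and $y^{a,b+\Delta}$. Its norm has moments of order $\Delta^{1/2}$. Taylor's formula gives
\[
\partial_b\E\Phi(y^{a,b})=-\tfrac12\,\E\big[D^2\Phi(y^{a,b})(\xi_{b,0,V},\xi_{b,0,V})\big].
\]
Both expressions are continuous in $(a,b)$, because $W$ is almost surely continuous at a fixed time and translations are continuous in $L^8$. Add them at $a=b=s$, expand the first by Taylor's formula, and use $\lambda\ve^2=1$.
\end{proof}

\subsection{Occupation Estimates}

Fix $s<0$ and $\theta\in[0,1]$. Until the proof of Proposition \ref{prop-key}, let
\[
y=y^s+\theta\ve\xi,\qquad(x,\varrho)=\Lambda_\chi(y).
\]
By \eqref{eq-xibound} and Lemma \ref{lem-noise}, $y$ is admissible. For $t\in(s,0]$, write $\sigma_t=\sigma_{s,t}$ and $\zeta_t=\zeta_{s,t}$, and define
\[
\ell(t)=\chi''(x(t))+F''(x(t)),\qquad R(t)=\big(2+|x(t)|+|\varrho(t)|\big)^{m+1},
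\]
\[
L=1+\int_s^0R(t)\big(1+\ell(t)\big)\,dt.
\]
All moments of $R(t)$ are $\lesssim1$.

\begin{lemma}\label{lem-occ}
For $t\in(s,0]$, $j\ge0$ and $p\ge1$:
\begin{enumerate}
\item[(a)] $\E[\ell(t)R(t)^j\br{\zeta_t}^j]\lesssim\br s^{(m+1)j}\sigma_t^{-1}$;
\item[(b)] $\nrm L_p\lesssim\br s^{m+2}$;
\item[(c)] $\E\ell(t)\lesssim\sigma_t^{-1/2}$ if $t\ge s+\ve^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak n$ be the standard normal density.

(a) Use \eqref{eq-coord} with $a=s$, and fix $y^\circ$. By \eqref{eq-slope}, $\int_\R\ell(t)\,d\zeta\le2/\sigma_t$. Let $R^\circ$ be the value of $R(t)$ at $\zeta=0$. The $(m+1)$st roots of $R(t)$ and $R^\circ$ differ by at most $C\br s|\zeta|$. Hence $R^\circ$ has moments $\lesssim\br s^{m+1}$, and
\[
\sup_\zeta R(t)^j\br\zeta^j\mathfrak n(\zeta)\lesssim\big(R^\circ+\br s^{m+1}\big)^j.
\]
Multiply the two bounds and take expectations.

(b) For $s\le a<t$, the same argument with $\zeta_{a,t}$ bounds the conditional expectation of $\ell(t)$, given $x$ up to time $a$, by $C/\sigma_{a,t}$. Since $\int_a^0\sigma_{a,t}^{-1}\,dt\lesssim\br s$, successive conditioning gives, for $n\in\N$,
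\[
\E\Big(\int_s^0\ell\,dt\Big)^n=n!\int_{s<t_1<\dots<t_n<0}\E\prod_i\ell(t_i)\,dt_1\cdots dt_n\lesssim\br s^n.
\]
Next, $\int R\ell\le(\int R^{2p}\ell)^{1/2p}(\int\ell)^{1-1/2p}$. The Cauchy--Schwarz inequality and (a) now give $\nrm{\int R\ell}_p\lesssim\br s^{m+2}$. Finally, $\nrm{\int R}_p\lesssim\br s$.

(c) If $t-s\ge1$, this follows from (a). Otherwise write $\sigma=\sigma_t$, so that $\ve\lesssim\sigma$. Let $I$ be an interval of length $\ve$ that supports $\chi''$ or $F''$. Fix $y^\circ$, and let $\zeta^*$ be the point closest to zero at which $x(t)\in I$. The conditional expectation of the corresponding term of $\ell(t)$ is at most $\mathfrak n(\zeta^*)/\sigma$. On the other hand, $\P(|\zeta-\zeta^*|\le1)\gtrsim\mathfrak n(\zeta^*)$, and on this event \eqref{eq-slope} shows that $x(t)$ is within $C\sigma$ of $I$. Thus the expectation of the term is
\[
\lesssim\sigma^{-1}\,\P\big(\operatorname{dist}(x(t),I)\le C\sigma\big).
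\]
We compare $x(t)$ with the $N$-server system. The processes $y$ and $y^N$ agree before time $s$, and by \eqref{eq-L2} they differ by $\lesssim\sigma+\ve$ in $L^2$ at each time in $[s,t]$. Proposition \ref{prop-rep} and Lemma \ref{lem-stab} give $\nrm{x(t)-\hX(t)}_1\lesssim\sigma$. By Markov's inequality and the last bound of Lemma \ref{lem-prelim},
\[
\P\big(\operatorname{dist}(x(t),I)\le C\sigma\big)\le\P\big(\operatorname{dist}(\hX(t),I)\le C\sigma+\sigma^{1/2}\big)+C\sigma^{1/2}\lesssim\sigma^{1/2}.\qedhere
\]
\end{proof}

\subsection{Derivative Estimates}

Fix $q\ge2$, to be chosen later, and let $\Xi$ be as in Lemma \ref{lem-green}. By \eqref{eq-xibound},
\[
|\xi(t)|\le H\br{t-s}^{-q},\qquad\text{where }H=C\br{W(s)}^q\br V^q\ge1.
\]
We write $\cK$ for any random variable of the form $C(\br s\,\Xi HL)^n$, where $n$ is bounded by an absolute constant. Its value may change from line to line. By Lemmas \ref{lem-prelim}, \ref{lem-green} and \ref{lem-occ},
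\begin{equation}\label{eq-K}
\nrm\cK_p\lesssim\br s^{n_1}\quad\text{for all }p,
\end{equation}
where $n_1$ depends on $m$ but not on $q$. Set
\[
\kappa=\br k^{-m}\br s^{-q}.
\]
The derivative at $y$ in the direction of a function $\eta=(\eta_1,\eta_2)$ supported in $[s,0]$ is denoted by $\partial_\eta$.

\begin{lemma}\label{lem-deriv}
Let $\eta$ and $\omega$ be supported in $[s,0]$, with $|\eta(t)|\le H\br{t-s}^{-q}$ and $|\omega|\lesssim1$. Then $\partial_\eta x$, $\partial_\omega x$, $\partial_\omega\partial_\eta x$ and $\partial_\omega^2x$ are bounded by $\cK$ on $[s,0]$. Moreover,
\begin{equation}\label{eq-D2}
D^2\Phi(y)(\eta,\eta)=\int_s^0\big[\chi''(x)A_1+F''(x)A_2+A_3\big]\,dt,
\end{equation}
where the functions $A_i$, defined in \eqref{eq-A} below, satisfy
\begin{align*}
|A_1|+|\partial_\omega A_1|&\le\kappa\cK R,\\
|A_2|+|\partial_\omega A_2|&\le\kappa\cK R\qquad\text{when $x(t)$ is in the support of $F$},\\
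|A_3|+|\partial_\omega A_3|&\le\kappa\cK R(1+\ell).
\end{align*}
\end{lemma}

\begin{proof}
Here $\pi=\chi'(x)$. Differentiating \eqref{eq-map} gives
\begin{gather*}
\partial_\eta x=\eta_1+\Gamma(\pi\eta_1),\qquad\partial_\eta\varrho=\eta_2-\gamma(0)\pi\,\partial_\eta x-\gamma'*(\pi\,\partial_\eta x),\\
\partial_\omega\partial_\eta x=\Gamma\big(\chi''(x)\,\partial_\eta x\,\partial_\omega x\big),\\
\partial_\omega\Gamma(t,u)=\int_u^t\Gamma(t,u')\,\chi''(x(u'))\,\partial_\omega x(u')\,\Gamma(u',u)\,du'.
\end{gather*}
Using Lemma \ref{lem-green} and $\int_s^0\ell\le L$, we obtain
\begin{equation}\label{eq-b1}
\begin{split}
|\partial_\omega x|+|\partial_\omega\varrho|+|\partial_\omega^2x|&\le\cK,\\
|\partial_\eta x(t)|+|\partial_\eta\varrho(t)|+|\partial_\omega\partial_\eta x(t)|&\le\cK\br{t-s}^{-q},\\
|\partial_\omega\partial_\eta\varrho(t)|&\le\cK(1+\ell(t))\br{t-s}^{-q},\\
\Gamma(t,u)+|\partial_\omega\Gamma(t,u)|&\le\cK\br{t-u}^{-q}.
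\end{split}
\end{equation}

Write $\ind_0=\ind_{[-1,0]}$, and on $[s,0]$ define
\begin{align*}
J_0(u)&=-\gamma(0)\ind_0(u)F(x(u))-\int_{-1}^0\gamma'(t-u)F(x(t))\,dt,\\
J_1(u)&=\ind_0(u)(c+\varrho(u))F'(x(u))+\pi(u)J_0(u),\\
J_2(u)&=J_0(u)+\int_u^0J_1(t)\Gamma(t,u)\,dt.
\end{align*}
The second derivative of $\Phi$ is the integral over $[-1,0]$ of
\[
(c+\varrho)F''(x)(\partial_\eta x)^2+2F'(x)\,\partial_\eta x\,\partial_\eta\varrho+(c+\varrho)F'(x)\,\partial_\eta^2x+F(x)\,\partial_\eta^2\varrho.
\]
By Fubini's theorem, the last two terms contribute
\[
\int_s^0\big[J_0\,\chi''(x)(\partial_\eta x)^2+J_1\,\partial_\eta^2x\big]\,du=\int_s^0J_2\,\chi''(x)(\partial_\eta x)^2\,du.
\]
This proves \eqref{eq-D2} with
\begin{equation}\label{eq-A}
A_1=J_2(\partial_\eta x)^2,\qquad A_2=\ind_0(c+\varrho)(\partial_\eta x)^2,\qquad A_3=2\,\ind_0F'(x)\,\partial_\eta x\,\partial_\eta\varrho.
\end{equation}

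By \eqref{eq-supp}, $2+|x|+|\varrho|\lesssim\br k^{-m}R$ whenever $x$ is in the support of $F$. In particular,
\begin{equation}\label{eq-b2}
|F(x)|+\br\varrho\,|F'(x)|\lesssim\br k^{-m}R,\qquad\br\varrho\,F''(x)\lesssim\br k^{-m}R\,\ell.
\end{equation}
Together with \eqref{eq-b1} and the decay of $\gamma'$, this gives
\begin{align*}
|J_0(u)|+|\partial_\omega J_0(u)|+|J_1(u)|&\le\br k^{-m}\cK R(u)\br u^{-q},\\
|\partial_\omega J_1(u)|&\le\br k^{-m}\cK R(u)(1+\ell(u))\br u^{-q}.
\end{align*}
Since $\br t^{-q}\br{t-u}^{-q}\le\br u^{-q}$ and $\int R(1+\ell)\le L$, it follows that
\[
|J_2(u)|+|\partial_\omega J_2(u)|\le\br k^{-m}\cK R(u)\br u^{-q}.
\]
The bound for $A_1$ now follows from \eqref{eq-b1} and $\br u^{-q}\br{u-s}^{-q}\le\br s^{-q}$. The bounds for $A_2$ and $A_3$ follow from \eqref{eq-b1}, \eqref{eq-b2} and the inequality preceding \eqref{eq-b2}, because $\br{t-s}^{-q}\lesssim\br s^{-q}$ for $t\in[-1,0]$.
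\end{proof}

\subsection{The Two Error Terms}

The first term of \eqref{eq-interp} measures the effect of waiting on the service noise.

\begin{lemma}\label{lem-second}
$\big|\E[D^2\Phi(y^s)(\xi,\xi)-D^2\Phi(y^s)(\xi^\circ,\xi^\circ)]\big|\lesssim\ve\kappa\br s^{n_1}$.
\end{lemma}

\begin{proof}
Take $\theta=0$. The quantities $\partial_\eta x(t)$ and $\partial_\eta\varrho(t)$ are integrals of $\eta$ against finite measures. By \eqref{eq-D2} and \eqref{eq-A}, there is therefore a matrix $\mathcal M$ of finite signed measures on $[s,0]^2$, not depending on $V$, such that
\[
D^2\Phi(y^s)(\eta,\eta)=\iint\eta(t)^{\mathsf T}\mathcal M(dt,dt')\,\eta(t').
\]
The estimates in Lemma \ref{lem-deriv} used only the absolute values of the kernels, so they show that
\begin{equation}\label{eq-M}
\iint\br{t-s}^{-q}\br{t'-s}^{-q}\,|\mathcal M|(dt,dt')\le\kappa\cK.
\end{equation}

Integrating over $V$ replaces $\xi_{s,w,V}(t)\otimes\xi_{s,w,V}(t')$ by its mean $\Sigma_w(t,t')$. Since $m_V$ is centered, $\Sigma_w(t,t')$ is the sum of a term that does not depend on $w$ and the term
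\[
(1,f(u))\otimes(1,f(u'))\;G(u\wedge u')\,\cg(u\vee u'),\qquad u=t-s-w,\quad u'=t'-s-w.
\]
The latter vanishes when $u\wedge u'\le0$. It is Lipschitz in $w$, and its derivative is $\lesssim\br{u\vee u'}^{-2q}$ when $u\wedge u'>0$. Hence
\[
|\Sigma_w(t,t')-\Sigma_0(t,t')|\lesssim w\br w^{2q}\br{t-s}^{-q}\br{t'-s}^{-q}.
\]
By \eqref{eq-M}, the quantity to be estimated is $\lesssim\kappa\,\E[W(s)\br{W(s)}^{2q}\cK]$. Now apply the Cauchy--Schwarz inequality, Lemma \ref{lem-prelim} and \eqref{eq-K}.
\end{proof}

The second term of \eqref{eq-interp} contains $\chi'''$ and $F'''$, which are of order $\ve^{-2}$. Its expectation is nevertheless bounded.

\begin{lemma}\label{lem-third}
There is $n_2$, depending on $m$ but not on $q$, such that
\[
\big|\E D^3\Phi(y)(\xi,\xi,\xi)\big|\lesssim\kappa\br s^{n_2}.
\]
\end{lemma}

\begin{proof}
Take $\eta=\xi$ in \eqref{eq-D2}, and differentiate once more in the direction $\xi$. Lemma \ref{lem-deriv}, applied with $\omega=\xi/H$, gives
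\[
\Big|D^3\Phi(y)(\xi,\xi,\xi)-\int_s^0\big[\chi'''(x)A_1+F'''(x)A_2\big]\partial_\xi x\,dt\Big|\le\kappa\cK.
\]
It remains to estimate $\int_s^0\E[\phi'''(x(t))B(t)]\,dt$, where $(\phi,B)$ is $(\chi,A_1\partial_\xi x)$ or $(F,A_2\partial_\xi x)$. In both cases, on the support of $\phi''$,
\begin{equation}\label{eq-B}
|B|+|\partial_\omega B|\le\kappa\cK R\qquad\text{whenever }|\omega|\lesssim1.
\end{equation}

For $t\le s+\ve^2$ we use $|\phi'''|\lesssim\ve^{-2}$. These times contribute at most $C\kappa\nrm\cK_2\sup_t\nrm{R(t)}_2\lesssim\kappa\br s^{n_1}$.

Now fix $t>s+\ve^2$, and use the decomposition \eqref{eq-coord} with $a=s$. The function $\xi$ does not depend on $\mathcal B$, and differentiation in $\zeta_t$ is the operator $\sigma_t\partial_\omega$. Let $S=\partial_\omega x(t)$. Then $S\ge1$ by \eqref{eq-slope}, $|\partial_\omega S|\le\cK$ by Lemma \ref{lem-deriv}, and
\[
\frac{\partial}{\partial\zeta_t}\,\phi''(x(t))=\sigma_tS\,\phi'''(x(t)).
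\]
For fixed $\ve$, all these quantities grow at most polynomially in $\zeta_t$. Gaussian integration by parts therefore gives
\[
\E\big[\phi'''(x(t))B(t)\big]=\E\Big[\phi''(x(t))\Big(\frac{\zeta_t}{\sigma_t}\,\frac{B(t)}S-\partial_\omega\frac{B(t)}S\Big)\Big].
\]
By \eqref{eq-B}, the remaining times contribute at most
\[
\kappa\int_{s+\ve^2}^0\E\big[\ell(t)\,\sigma_t^{-1}\,\br{\zeta_t}R(t)\,\cK\big]\,dt,
\]
where the integral is zero if $s+\ve^2\ge0$. Apply H\"older's inequality with exponents $5/4$, $10$ and $10$ for the measure $\ell(t)\,dt\,d\P$. The last integral is at most
\[
\Big(\int_{s+\ve^2}^0\sigma_t^{-5/4}\,\E\ell(t)\,dt\Big)^{4/5}\Big(\int_s^0\E\big[\ell(t)\br{\zeta_t}^{10}R(t)^{10}\big]dt\Big)^{1/10}\big(\E[\cK^{10}L]\big)^{1/10}.
\]
By Lemma \ref{lem-occ}(c), the first integrand is $\lesssim\sigma_t^{-7/4}\lesssim1+(t-s)^{-7/8}$, which is integrable at $t=s$. The other two factors are bounded by powers of $\br s$ that do not depend on $q$, by Lemma \ref{lem-occ}(a) and \eqref{eq-K}.
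\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-key}]
Choose $q=(n_1\vee n_2)+2$. By Lemmas \ref{lem-interp}, \ref{lem-second} and \ref{lem-third},
\[
\Big|\frac d{ds}\,\E\Phi(y^s)\Big|\lesssim\ve\br k^{-m}\br s^{-2}.
\]
Hence $|\E\Phi(y^N)-\E\Phi(y^s)|\lesssim\ve\br k^{-m}$ for all $s\le0$.

Let $s\to-\infty$. By \eqref{eq-L2}, $y^s(t)\to y^\infty(t)$ in $L^2$ for each $t$, and then in every $L^p$, since all moments are bounded. By Lemma \ref{lem-stab} and dominated convergence, both components of $\Lambda_\chi(y^s)$ converge in $L^2$ to those of $\Lambda_\chi(y^\infty)$ at each time. Thus $\E\Phi(y^s)\to\E\Phi(y^\infty)$.
\end{proof}

\section{Proofs of Main Theorems}\label{sec-proofs}

\subsection{The Limit Equation and the General Estimate}

\begin{proof}[Proof of Proposition \ref{prop-exist}]
Take $\beta_0=\beta$. Existence and uniqueness follow from Lemmas \ref{lem-noise}, \ref{lem-exist} and \ref{lem-stab}. The iteration in Lemma \ref{lem-exist} commutes with time shifts, which gives stationarity. By \eqref{eq-slope} with $(a,t)=(-1,0)$, the conditional law of $X_\beta$ given $y^\circ$ has a density bounded by $1/\sigma_{-1,0}$.
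\end{proof}

\begin{proof}[Proof of Theorem \ref{th-general}]
It only remains to remove the smoothing. Let $y$ be $y^N$ or $y^\infty$, and put
\[
(x,\varrho)=\Lambda_{\varphi_\beta}(y),\qquad(x_\chi,\varrho_\chi)=\Lambda_\chi(y).
\]
By Lemma \ref{lem-stab} and \eqref{eq-map}, $x-x_\chi$ and $\varrho-\varrho_\chi$ have $L^p$ norms $\lesssim\ve$ at each time. By \eqref{eq-supp}, the difference $|(c+\varrho_\chi)F(x_\chi)-(c+\varrho)F_k(x)|$ is at most
\[
\Big(|\varrho_\chi-\varrho|\,\br{x_\chi}+\br\varrho\,\big(\ve+|x_\chi-x|\big)\Big)\,\ind_{\{\br k\le2(\br x\vee\br{x_\chi})\}}.
\]
All moments of $x$, $x_\chi$ and $\varrho$ are $\lesssim1$, so this has expectation $\lesssim\ve\br k^{-m}$. Since $(x,\varrho)$ is stationary,
\[
\big|\E\Phi(y)-\E[(c+\varrho(0))F_k(x(0))]\big|\lesssim\ve\br k^{-m}.
\]
The theorem follows from Propositions \ref{prop-rep} and \ref{prop-key}.
\end{proof}

\subsection{The Berry--Esseen Bound}

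\begin{proof}[Proof of Theorem \ref{th-BE}]
Define
\[
H_+(k)=\E\big[\nu_\beta(h)(X_\beta-k)^+\big],\qquad H_-(k)=-\E\big[\nu_\beta(h)(k-X_\beta)^+\big].
\]
Since $X_\beta$ and $\nu_\beta(h)$ have moments $\lesssim1$, the local Lipschitz constant of $H_+$ at $k\ge-1$ is $\lesssim\br k^{-m}$. The same holds for $H_-$ at $k\le1$.

Given $k\in\R$, let $k'$ be the point of $\ve(\Z-\lambda)$ in $(k,k+\ve]$. Then $\{\hX>k\}=\{\hX\ge k'\}$. Lemma \ref{lem-cross} and Theorem \ref{th-general}, applied at $k'$ with $f=h$ and $c=0$, give
\begin{equation}\label{eq-H}
\begin{split}
|\P(\hX>k)-H_+(k)|&\lesssim\ve\br k^{-m},\qquad k\ge0,\\
|\P(\hX\le k)-H_-(k)|&\lesssim\ve\br k^{-m},\qquad k<0.
\end{split}
\end{equation}

It remains to identify $H_\pm$, which depend on $(N,\lambda)$ only through $\beta$. Fix $\beta$, and let $N\to\infty$ with $\lambda$ determined by $N=\lambda+\beta\sqrt\lambda$. For $k\ge0$, \eqref{eq-H} with $m=2$ shows that
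\[
\E(\hX-k)^+=\int_k^\infty\P(\hX>u)\,du\ \longrightarrow\ \int_k^\infty H_+(u)\,du.
\]
By Theorem \ref{th-general} with $f=0$ and $c=1$, the limit also equals $\E(X_\beta-k)^+$. Differentiating in $k$ gives $H_+(k)=\P(X_\beta>k)$ for $k\ge0$, since both sides are continuous. In the same way, $H_-(k)=\P(X_\beta\le k)$ for $k<0$. This proves the upper bound.

For the lower bound, choose $C$ with $\P(|X_\beta|\le C)\ge1/2$ for all $\beta\ge\beta_0$. The interval $[-C,C]$ meets at most $2C/\ve+2$ of the open gaps of the lattice $\ve(\Z-\lambda)$. Since $X_\beta$ has no atoms, it lies in one of these gaps with probability $\gtrsim\ve$. The variable $\hX$ never does.
\end{proof}

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor-mom}]
Recall that $\ve Q=(\hX-\beta)^+$, and apply Theorem \ref{th-general} with $f=0$ and $c=1$. For $j=1$, take $k=\beta$. For $j\ge2$, take $m=j$ and use
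\[
((x-\beta)^+)^j=j(j-1)\int_\beta^\infty(k-\beta)^{j-2}(x-k)^+\,dk.
\]
Finally, (F2) and Lemma \ref{lem-prelim} give $\E(\sqrt\lambda\,W)^j=\E(\ve Q)^j+O(\ve)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-staff}]
By (F2), $\P(W>0)=\P(\hX\ge\beta)$. Part (a) follows from Theorem \ref{th-BE} and the bound $\P(\hX=\beta)\le\ve$.

For (b), the iteration in Lemma \ref{lem-exist} shows that $X_\beta$ is nonincreasing in $\beta$. Thus $\alpha(\beta)\to0$ as $\beta\to\infty$. Lemma \ref{lem-stab} and the density bound show that $\alpha$ is continuous. Taking expectations in \eqref{eq-limit} gives $\E(\beta-X_\beta)^+=\beta$. Hence $1-\alpha(\beta)\le Cr+\beta/r$ for every $r>0$, where $C$ is the density bound, and so $\alpha(\beta)\to1$ as $\beta\downarrow0$.

Next, let $\beta$ range over a compact subset of $(0,\infty)$, and let $0<\delta\le1$. Use \eqref{eq-coord} with $(a,t)=(-1,0)$. With probability at least $1/2$, the value of $X_\beta$ at $\zeta=0$ lies in a fixed bounded set. On this event, \eqref{eq-slope} shows that $\{\zeta:\beta<X_\beta\le\beta+\delta\}$ is an interval of length at least a constant times $\delta$, contained in a fixed bounded set. Therefore, for some $c_1>0$,
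\begin{equation}\label{eq-steep}
\alpha(\beta)-\alpha(\beta+\delta)\ge\P(\beta<X_\beta\le\beta+\delta)\ge c_1\delta.
\end{equation}
So $\alpha$ is a decreasing homeomorphism onto $(0,1)$.

Let $\beta_*=\alpha^{-1}(\alpha_*)$, and write $N=\lambda+\beta_*\sqrt\lambda+j$, so that $\beta=\beta_*+j\ve$. By (a) and \eqref{eq-steep}, there is $j_0$ such that, for all large $\lambda$, $\P(W>0)<\alpha_*$ if $j\in[j_0,j_0+1]$, and $\P(W>0)>\alpha_*$ if $j\in[-j_0-1,-j_0]$. By (F1), $\P(W>0)$ is nonincreasing in $N$, and (b) follows.
\end{proof}

\end{document}
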